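# COMPARING FILLING SLOPES AND CUBICAL DIMENSION OF 3-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The slope of a Dehn filling forces a lower bound on the dimension of the cube complexes on which the filled manifold's group can act. Let $X$ be a compact orientable 3-manifold bounded by a torus. If $\pi_1(X(p/q))$ acts on a $d$-dimensional CAT(0) cube complex and the core of the filling fixes no point, then
$$\log\max(|p|,|q|)\le C_X\,d^3 .$$
Consequently the cubical dimension of closed hyperbolic 3-manifolds is unbounded, even among those of Heegaard genus two and volume less than $2.03$. It also follows that, for every $k$, immersed essential surfaces with the $k$-plane property have only finitely many boundary slopes. This extends theorems of Hatcher [Ha] and Li [Li].

## 1. Introduction

Some thirty years ago Sageev [Sa] found that essential surfaces in a 3-manifold, even when they cross themselves, are dual to an action of the fundamental group on a CAT(0) cube complex. It is now known, from work of Kahn-Markovic [KM] and Bergeron-Wise [BW], that the group of every closed hyperbolic 3-manifold acts properly and cocompactly on such a complex. Agol's proof of the virtual Haken conjecture [Ag] begins from this fact.

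The existence theorem says little about the size of the complex. Define the *cubical dimension* of $M$ to be the least dimension of a CAT(0) cube complex on which $\pi_1(M)$ acts, by cubical automorphisms, with finite point stabilizers. (We do not ask that the action be cocompact.) The question considered here is whether there is one bound on the cubical dimension of all closed hyperbolic 3-manifolds.

The closest earlier work that we know concerns boundary slopes. Let $X$ be a 3-manifold bounded by a torus. Hatcher [Ha] proved that embedded essential surfaces in $X$ have finitely many boundary slopes. These surfaces correspond to actions on trees, the cube complexes of dimension one. For immersed surfaces the statement is false [Ba]. Li [Li] recovered it for surfaces with the 4-plane property, provided $X$ contains no closed essential embedded surface. He deduced that only finitely many fillings of such an $X$ have a nonpositively curved cubing. His theorem does not reach cube complexes of dimension greater than three. Outside of 3-manifolds, Jankiewicz [Ja] has constructed small cancellation groups of arbitrarily large cubical dimension.

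We show that there is no uniform bound. If $X$ is any hyperbolic manifold with one cusp, then the cubical dimension of the filling $X(p/q)$ tends to infinity with the slope, at least as fast as a multiple of $(\log\max(|p|,|q|))^{1/3}$. (See Corollary 6.3.) Surgeries on the figure eight knot are examples. The reason is that, in any action of low dimension, the core of the filling must fix a point. (See Corollary 6.2.) The same estimate extends Li's finiteness theorem to the $k$-plane property for all $k$, with no hypothesis on closed surfaces. (See Corollary 6.5.)

The plan of the proof resembles that of Scharlemann and Schultens [SS]. To limit the structure along the canonical tori of a manifold, they cut the manifold into standard pieces, move the tori into a preferred position, and add up a count made one piece at a time. Our pieces are tetrahedra, and our count is a skew form rather than an Euler characteristic.

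Several of the ingredients are borrowed. Generic nilpotent operators on partially ordered sets were studied by Gansner [Ga]. The determinant coordinates are those of Fock and Goncharov [FG], in the form for lattices used by Kamnitzer [Ka]. The cancellation in Lemma 4.2 is a version of the Neumann-Zagier identity [NZ], which is known in higher rank (compare [BFG], [GTZ]). The use of a vanishing intersection form to restrict slopes is Hatcher's. What appears to be new is that any four vertices of a $d$-dimensional cube complex determine, canonically, four lattices in a vector space of dimension $14d$. This makes the algebra available although no linear representation of the group is present.

The paper runs as follows. Section 2 puts cube complexes and immersed surfaces into one setting. Section 3 passes from half-spaces to lattices, and from lattices to arrays of numbers. In Section 4 we make the count in a tetrahedron, and show that it bounds the slope when the boundary torus is in a standard position. Section 5 supplies that position. The results are collected in Section 6.

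## 2. Walls and their slopes

Throughout, $X$ is a compact connected orientable 3-manifold whose boundary is a single torus, and $G=\pi_1(X)$. Fix a basis $\mu,\ell$ of $\pi_1(\partial X)$. The *slope* $p/q$ is the primitive element $s=\mu^p\ell^q$, up to inversion. The Dehn filling along $s$ is $X(s)$.

**Definition 2.1.** *A* wall system *is a $G$-set $Y$ together with a $G$-invariant collection $\mathcal H$ of subsets of $Y$, called* half-spaces. *We require that $\mathcal H$ be closed under complement, and that any two points of $Y$ be separated by only finitely many half-spaces.*

*Half-spaces $h,h'$* cross *if $h\cap h'$, $h-h'$, $h'-h$ and $Y-(h\cup h')$ are all non-empty. For $d\ge1$, the system has* dimension at most $d$ *if no $d+1$ half-spaces cross pairwise.*

**Definition 2.2.** *A wall system* has slope $s$ *if there are a basis $s,z$ of $\pi_1(\partial X)$ and a point $x\in Y$ fixed by $s$ so that the points $x_j=z^jx$ have these properties:*

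- *For each $h\in\mathcal H$, the set $\{j\in\mathbb Z: x_j\in h\}$ is empty, a half-line, or all of $\mathbb Z$.*
- *Some half-space separates $x_0$ from $x_1$.*

There are two sources of examples.

**Lemma 2.3.** *Suppose $\pi_1(X(s))$ acts on a CAT(0) cube complex of dimension at most $d$, and the core of the filling fixes no point. Then there is a wall system of dimension at most $d$ that has slope $s$.*

**Proof:** Pass to the cubical subdivision, which has the same dimension. Let $Y$ be its set of vertices and let $\mathcal H$ consist of the sides of its hyperplanes. Pairwise crossing hyperplanes pass through a common cube [Sa], so this system has dimension at most $d$.

The element $s$ acts trivially, and $z$ acts as the core. Haglund [Hg] proved that, after subdivision, an automorphism of a CAT(0) cube complex either fixes a vertex or translates a bi-infinite combinatorial geodesic. Take $x$ on such a geodesic for $z$. A combinatorial geodesic crosses each hyperplane at most once, and both conditions of 2.2 follow. □

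Now suppose $\partial X$ is incompressible. Let $S$ be a compact surface with non-empty boundary, properly immersed in $X$, whose boundary is embedded as a collection of curves of slope $s$. The lifts of the universal covers of its components to the universal cover $\tilde X$ are its *sheets*. We say that $S$ is *essential with the $k$-plane property* if

- each sheet is properly embedded;
- distinct boundary lines of a sheet lie in distinct components of $\partial\tilde X$ (this is injectivity on relative $\pi_1$);
- among any $k$ sheets, some two are disjoint.

**Lemma 2.4.** *Such a surface gives a wall system of dimension at most $k-1$ that has slope $s$.*

**Proof:** Let $Y$ be the set of components of the complement of the sheets. Each sheet separates $\tilde X$, and so divides $Y$ into two half-spaces. The family of sheets is locally finite, and disjoint sheets give half-spaces that do not cross.

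The boundary plane preserved by $\pi_1(\partial X)$ is cut by the sheets into parallel strips. Each strip is preserved by $s$, and $z$ translates the sequence of strips. Let $x$ be the component containing one strip. A sheet meets the plane in at most one line, so the conditions of 2.2 hold. □

Only one topological fact about $X$ will be used, namely that its boundary is null-homologous. Recall that $H_*(G;\mathbb Z)$ is the homology of the complex generated by ordered tuples $(g_0,\dots,g_m)$, taken up to left translation. The cycle
$$c(\mu,\ell)=(1,\mu,\mu\ell)-(1,\ell,\mu\ell)$$
represents the image of a fundamental class of $\partial X$. Hence it is a boundary.

**Definition 2.5.** *The* size *$\tau$ of $(X;\mu,\ell)$ is the least number so that each of $c(\mu,\ell)$ and $c(\mu,\ell^{-1})$ is the boundary of a sum of at most $\tau$ terms $\pm(g_0,g_1,g_2,g_3)$.*

## 3. Half-spaces vs. lattices

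Fix a wall system of dimension at most $d$, and set $n=14d$.

Take an indeterminate $c_{hh'}$ for each pair of half-spaces $h'\subsetneq h$. Let $\Bbbk$ be the field of rational functions over $\mathbb Q$ in these indeterminates. Let $O=\Bbbk[[t]]$ and $K=\Bbbk((t))$. A *lattice* in $K^r$ is the $O$-span of a basis.

An automorphism $\sigma$ of $\Bbbk$ acts on $O$ and $K$ through the coefficients, fixing $t$. The word *semilinear* will always refer to such a $\sigma$. Each $g\in G$ gives one, by $\sigma_g(c_{hh'})=c_{gh,gh'}$.

**Definition 3.1.** *A* configuration *is an $O$-module $M$ of finite length, with a finite family of submodules $(M_x)_{x\in A}$ whose sum is $M$ and whose intersection is $0$. Its* restriction *to a non-empty subset $B\subset A$ is the module*
$$\sum_{x\in B}M_x\Big/\bigcap_{x\in B}M_x,$$
*with the images of the $M_x$, $x\in B$.*

*A family of lattices $(L_x)_{x\in A}$ in $K^r$* realizes *the configuration if there is an $O$-linear surjection $\pi:\sum L_x\to M$ with $L_x=\pi^{-1}(M_x)$ for every $x$.*

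Note that a subfamily of a realization realizes the corresponding restriction.

**Lemma 3.2.** *If $M$ can be generated by $r$ elements, then the configuration has a realization in $K^r$.*

*Suppose $(L_x)$ and $(L'_x)$ realize $(M,M_x)$ and $(M',M'_x)$ in $K^r$, and $\theta:M\to M'$ is a semilinear bijection carrying each $M_x$ to $M'_x$. Then some semilinear bijection of $K^r$ carries each $L_x$ to $L'_x$.*

**Proof:** For the first statement, take the preimages of the $M_x$ under a surjection $O^r\to M$.

For the second, let $u_1,\dots,u_w$ be a minimal generating set of $M$. Lift it to $e_1,\dots,e_w\in\sum L_x$. The lifts are independent modulo $t$, so they extend to a basis $e_1,\dots,e_r$ of $\sum L_x$. After subtracting combinations of $e_1,\dots,e_w$, we may assume that the other basis vectors lie in the kernel of $\pi$.

In the same way construct a basis $e'_1,\dots,e'_r$ of $\sum L'_x$, starting from the generators $\theta(u_i)$. If $\theta$ is $\sigma$-semilinear, then the map $\sum a_ie_i\mapsto\sum\sigma(a_i)e'_i$ covers $\theta$. So it carries the preimage of $M_x$ to the preimage of $M'_x$. □

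**Definition 3.3.** *For a finite set $\mathcal P\subset\mathcal H$, let $M(\mathcal P)$ be the $\Bbbk$-vector space with basis $\mathcal P$. Make it an $O$-module by letting $t$ act as the nilpotent operator*
$$t\cdot h=\sum_{h'\in\mathcal P,\ h'\subsetneq h}c_{hh'}\,h'.$$

*For a finite non-empty $A\subset Y$, let $\mathcal H(A)$ be the set of half-spaces that contain some but not all of $A$. The* configuration of $A$ *is the module $M(\mathcal H(A))$, with $M_x$ spanned by the half-spaces that do not contain $x$.*

Each $M_x$ is a submodule, since $x\notin h$ and $h'\subset h$ imply $x\notin h'$.

**Lemma 3.4.**

1. *For $B\subset A$, the restriction to $B$ of the configuration of $A$ is the configuration of $B$.*
2. *Each $g\in G$ gives a semilinear bijection from the configuration of $A$ to that of $gA$.*
3. *If $\mathcal P$ has no $w+1$ elements that are pairwise incomparable under inclusion, then $M(\mathcal P)$ can be generated by $w$ elements.*
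4. *If $|A|\le4$, then the configuration of $A$ has a realization in $K^n$.*

**Proof:** The sum of the $M_x$, $x\in B$, is spanned by those $h\in\mathcal H(A)$ that do not contain $B$. Their intersection is spanned by those disjoint from $B$. So the quotient has basis $\mathcal H(B)$, with the required action of $t$. This proves (1). For (2), extend $h\mapsto gh$ semilinearly with respect to $\sigma_g$.

For (3), Dilworth's theorem [Di] partitions $\mathcal P$ into at most $w$ chains. Specialize $c_{hh'}$ to $1$ when $h'$ immediately precedes $h$ in one of the chains, and to $0$ otherwise. The specialized matrix of $t$ has rank at least $|\mathcal P|-w$, so the original matrix does too. Thus $M(\mathcal P)/tM(\mathcal P)$ has dimension at most $w$, and Nakayama's lemma applies.

Finally, suppose two half-spaces in $\mathcal H(A)$ meet $A$ in the same subset. Then they contain a common point and omit a common point, so they cross unless they are comparable. Since $A$ has at most $14$ proper non-empty subsets, at most $14d$ elements of $\mathcal H(A)$ are pairwise incomparable. Now (4) follows from (3) and Lemma 3.2. □

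We next record the relative position of lattices by numbers. In Section 5 real powers of $t$ will be needed. So let $\hat K\supset K$ be the field of Hahn series over $\Bbbk$, that is, of series in real powers of $t$ whose support is well ordered. Let $\operatorname{val}$ be its valuation and $\hat O$ its valuation ring. A lattice in $\hat K^n$ is the $\hat O$-span of a basis. Lattices in $K^n$ and semilinear bijections of $K^n$ extend in the obvious way.

**Definition 3.5.** *An* $m$-array *is a real function $F$ on the set of $(m+1)$-tuples $\mathbf i=(i_0,\dots,i_m)$ of non-negative integers with sum $n$. Its* face *$\partial_lF$ is the $(m-1)$-array obtained by setting $i_l=0$.*

*Given lattices $L_0,\dots,L_m$ in $\hat K^n$, let $f(\mathbf i)$ be the least value of $\operatorname{val}\det(v_1,\dots,v_n)$ when the first $i_0$ vectors are taken from $L_0$, the next $i_1$ from $L_1$, and so on. The* array of $(L_0,\dots,L_m)$ *is*
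$$F(\mathbf i)=f(\mathbf i)-\frac1n\sum_{j=0}^m i_j\,f(n\epsilon_j),$$
*where $\epsilon_j$ is the $j$-th unit vector.*

By multilinearity, the least value is attained with vectors taken from fixed bases of the lattices. It is finite because each lattice spans $\hat K^n$.

Suppose $F$ is a 3-array and $\beta$ is a 4-tuple of non-negative integers with sum $n-2$. Write $F_{ij}=F(\beta+\epsilon_i+\epsilon_j)$ and
$$P_\beta=F_{01}+F_{23},\qquad Q_\beta=F_{02}+F_{13},\qquad R_\beta=F_{03}+F_{12}.$$
Call $F$ *balanced* if, for every $\beta$, at least two of these three numbers are equal.

**Lemma 3.6.** *The array of $(L_0,\dots,L_m)$ is unchanged if one lattice is multiplied by a scalar, or if one semilinear bijection is applied to all the lattices. Its face $\partial_l$ is the array of the family with $L_l$ omitted. When $m=3$ the array is balanced.*

**Proof:** Multiplying $L_j$ by a scalar adds a multiple of $i_j$ to $f$, and a semilinear bijection adds a constant. Neither changes $F$. The statement about faces is immediate.

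Let $m=3$. Fix a basis of each $L_j$, and take vectors $v^j_1,\dots,v^j_n\in L_j$ whose coordinates in that basis lie in $\Bbbk$. Let $D(\mathbf i)$ be the determinant formed from the first $i_j$ vectors of each list. The coefficient of $t^{f(\mathbf i)}$ in $D(\mathbf i)$ is a non-zero polynomial in the coordinates. Since $\Bbbk$ is infinite, the vectors can be chosen so that $\operatorname{val}D(\mathbf i)=f(\mathbf i)$ for all $\mathbf i$ at once.

Fix $\beta$ and write $D_{ij}=D(\beta+\epsilon_i+\epsilon_j)$. These six determinants have $n-2$ columns in common, so they satisfy a Plücker relation
$$D_{01}D_{23}\pm D_{02}D_{13}\pm D_{03}D_{12}=0.$$
The least valuation among the three terms must therefore occur twice. Passing from $f$ to $F$ subtracts the same number from all three valuations. □

**Corollary 3.8.** *Each tuple of at most four points of $Y$, not necessarily distinct, has a well-defined array. The array is unchanged by the action of $G$, its faces are the arrays of the subtuples, and the array of a 4-tuple is balanced.*

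**Proof:** Realize the configuration of the underlying set in $K^n$, and take the array of the corresponding tuple of lattices. Now apply Lemmas 3.2, 3.4 and 3.6. □

## 4. The count

For linear functionals $\phi,\psi$ on arrays, let $\phi\wedge\psi$ be the skew form
$$(\phi\wedge\psi)(F,F')=\phi(F)\psi(F')-\psi(F)\phi(F').$$
Let $[\mathbf i]$ denote the functional that evaluates at $\mathbf i$.

**Definition 4.1.** *For a triple $\beta$ of non-negative integers with sum $n-2$, set*
$$\phi_0=[\beta+\epsilon_1+\epsilon_2],\qquad \phi_1=[\beta+\epsilon_0+\epsilon_2],\qquad \phi_2=[\beta+\epsilon_0+\epsilon_1].$$
*Define a skew form on 2-arrays by*
$$\Omega=\sum_\beta(\phi_0\wedge\phi_1+\phi_1\wedge\phi_2+\phi_2\wedge\phi_0)=\sum_\beta(\phi_1-\phi_0)\wedge(\phi_2-\phi_1).$$

**Lemma 4.2.** *Suppose $F$ and $F'$ are 3-arrays and, for each $\beta$, one of the equations $P_\beta=Q_\beta$, $Q_\beta=R_\beta$, $R_\beta=P_\beta$ holds for both of them. Then*
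$$\sum_{l=0}^3(-1)^l\,\Omega(\partial_lF,\partial_lF')=0.$$

**Proof:** By hypothesis, each of the forms
$$W_\beta=P_\beta\wedge Q_\beta+Q_\beta\wedge R_\beta+R_\beta\wedge P_\beta$$
vanishes on $(F,F')$. Expanding $W_\beta$ gives twelve terms,
$$W_\beta=\sum_{(i,j,k,l)}[\beta+\epsilon_k+\epsilon_i]\wedge[\beta+\epsilon_k+\epsilon_j],$$
one for each even permutation $(i,j,k,l)$ of $(0,1,2,3)$.

Now sum over $\beta$. If $\beta_l>0$, the term indexed by $(\beta;i,j,k,l)$ cancels the term indexed by $(\beta+\epsilon_k-\epsilon_l;j,i,l,k)$. The terms that remain have $\beta_l=0$. For given $l$ and $\beta$ there are three of them, and their sum is $(-1)^l$ times the summand of $\Omega$ belonging to $\beta$ on the face $\partial_l$. So $\sum_\beta W_\beta(F,F')$ is the alternating sum in the statement. □

**Definition 4.3.** *Suppose $U=(U_0,\dots,U_n)$ and $V=(V_0,\dots,V_n)$ are real sequences that begin and end with $0$. Let $T(U,V)$ be the 2-array*
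$$(i,j,k)\mapsto -U_i-V_{n-k}.$$

In the next theorem sums of arrays are formal: they are taken in the free abelian group on the set of arrays. As usual, $\partial=\sum(-1)^l\partial_l$.

**Theorem 4.4.** *Let $a,b$ be coprime positive integers, and let $S=(S_0,\dots,S_n)$ be a non-zero real sequence with $S_0=S_n=0$. Suppose there are balanced 3-arrays $F_1,\dots,F_m$ and signs so that*
$$\partial(\pm F_1\pm\dots\pm F_m)=T(aS,bS)-T(bS,aS).$$
*Then $\max(a,b)\le4^N$, where $N=(m+1)\binom{n+3}{3}$.*

**Proof:** We may assume $a\ne b$. The two arrays on the right are then distinct, since they differ at $(i,n-i,0)$ whenever $S_i\neq0$. So the $4m$ signed faces on the left can be matched in pairs of equal arrays with opposite signs, leaving two faces over.

Regard the entries of the $m$ arrays as unknowns, and add unknowns $U_i,V_i$ for $0<i<n$. There are at most $N$ unknowns in all. Consider these homogeneous linear equations:

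1. Matched faces have the same entries.
2. For each of the $m$ arrays and each $\beta$, one equation between two of $P_\beta,Q_\beta,R_\beta$, chosen so that it holds for the given array.
3. The two faces left over are $T(U,V)$ and $T(V,U)$.

Each equation has at most four terms, with coefficients $\pm1$. The given arrays, with $U=aS$ and $V=bS$, are a solution.

**Step 1:** For any solution define $u,v\in\mathbb R^n$ by $u_r=U_r-U_{r-1}$ and $v_r=V_r-V_{r-1}$. We claim that any two solutions satisfy
$$\langle u,v'\rangle=\langle u',v\rangle. \tag{$*$}$$

Apply Lemma 4.2 to each of the $m$ arrays and add, with the given signs. The matched faces cancel, leaving
$$\Omega\big(T(U,V),T(U',V')\big)-\Omega\big(T(V,U),T(V',U')\big)=0.$$
For $\beta=(i,j,k)$, the functionals $\phi_1-\phi_0$ and $\phi_2-\phi_1$ take the values $-u_{i+1}$ and $-v_{n-k}$ on $T(U,V)$. As $\beta$ varies, $(r,e)=(i+1,n-k)$ runs once through the pairs $1\le r<e\le n$. So the equation reads
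$$0=\sum_{r<e}(u_rv'_e-u'_rv_e)-\sum_{r<e}(v_ru'_e-v'_ru_e)=\sum_{r\ne e}(u_rv'_e-u'_rv_e).$$
The entries of $u$ sum to zero, as do those of $u'$. Hence the last sum equals $\langle u',v\rangle-\langle u,v'\rangle$, and this proves $(*)$.

**Step 2:** For real parameters $(\xi,\eta)\ne(0,0)$, adjoin the equations
$$\eta U_i=\xi V_i,\qquad 0<i<n.$$
A solution of the enlarged system has $(u,v)=(\xi w,\eta w)$ for some $w\in\mathbb R^n$. Call the ratio $\xi:\eta$ *special* if there is a solution with $w\ne0$.

Solutions for two ratios satisfy $(\xi\eta'-\xi'\eta)\langle w,w'\rangle=0$, by $(*)$. So different special ratios give orthogonal vectors $w$, and at most $n$ ratios are special.

At every other ratio the enlarged system has the same space of solutions, namely the solutions of (1)-(3) with $U=V=0$. Let $\rho\le N$ be the rank of the system at these ratios. The ratio $a:b$ is special, so at $(a,b)$ the space of solutions is strictly larger and the rank is less than $\rho$.

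**Step 3:** Choose a $\rho\times\rho$ minor of the enlarged system that is not identically zero in $(\xi,\eta)$. Each row is either constant or homogeneous linear in $(\xi,\eta)$, so the minor is a homogeneous polynomial with integer coefficients. Each row has at most four terms, so these coefficients are at most $4^\rho$ in absolute value.

The polynomial vanishes at $(a,b)$. Since $a$ and $b$ are coprime and positive, each of them divides one of its two extreme non-zero coefficients. Hence $a,b\le4^\rho$. □

## 5. Straightening the torus

The two triangles of $\partial X$ need not have arrays of the form required by Theorem 4.4. We will move them, by means of six more tetrahedra, to triangles whose vertices lie along a line in a building.

The following facts about the Bruhat-Tits building $\mathcal B$ of $PGL_n(K)$ are standard (see [AB, Sections 6.9 and 11.2] and [Pa]).

- A basis $e_1,\dots,e_n$ of $K^n$ and a vector $\gamma\in\mathbb R^n$ determine an additive norm $\alpha(\sum a_re_r)=\min_r(\operatorname{val}a_r-\gamma_r)$. The points of $\mathcal B$ are these norms, up to adding a constant.
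- The norms given by one basis form an *apartment*, a convex copy of the Euclidean space $\mathbb R^n/\mathbb R(1,\dots,1)$. Any two points lie in a common apartment.
- $\mathcal B$ is a complete CAT(0) simplicial complex with finitely many shapes of simplices. Its vertices are the lattices in $K^n$, up to scale. Semilinear bijections of $K^n$ act by simplicial isometries.

To a norm $\alpha$ associate the $\hat O$-span of the vectors $t^{-\alpha(v)}v$, for $0\neq v\in K^n$. This is the lattice $\bigoplus_r\hat O\,t^{\gamma_r}e_r$. So every point of $\mathcal B$ gives a lattice in $\hat K^n$ up to scale, in a way that commutes with semilinear bijections.

Suppose now that the wall system has slope $s$, and let $z$ and $x_j$ be as in 2.2. Fix an integer $J\ge1$.

**Lemma 5.1.** *The configuration of $A=\{x_0,\dots,x_J\}$ has a realization $L_0,\dots,L_J$ in $K^n$ with the following property. There is a semilinear bijection $Z$ of $K^n$, with no fixed point in $\mathcal B$, so that $ZL_j=L_{j+1}$ for $0\le j<J$.*

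**Proof:** By 2.2, each half-space in $\mathcal H(A)$ contains exactly one of $x_0$ and $x_J$. Let $\mathcal P^+$ consist of those containing $x_J$, and $\mathcal P^-$ of those containing $x_0$. No element of $\mathcal P^+$ is comparable to an element of $\mathcal P^-$. So the configuration of $A$ is the direct sum of configurations on $M(\mathcal P^+)$ and $M(\mathcal P^-)$.

Two incomparable elements of $\mathcal P^+$ cross, and the same is true in $\mathcal P^-$. By 3.4(3) each summand can be generated by $d$ elements. So the summands have realizations $(L_j^+)$ and $(L_j^-)$ in $K^{7d}$. Put $L_j=L_j^+\oplus L_j^-$.

The element $z$ carries the configuration of $\{x_0,\dots,x_{J-1}\}$ semilinearly to that of $\{x_1,\dots,x_J\}$, and it respects the two summands. Lemma 3.2 gives $\sigma_z$-semilinear bijections $Z^\pm$ with $Z^\pm L_j^\pm=L_{j+1}^\pm$ for $0\le j<J$. Put $Z=Z^+\oplus Z^-$.

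Let $\delta>0$ be the number of half-spaces that contain $x_1$ but not $x_0$. Then $L_1^+\subset L_0^+$ and $L_0^-\subset L_1^-$, each with quotient of length $\delta$. Semilinear bijections preserve such lengths. So for every $j>0$, the lattice $(Z^+)^jL_0^+$ lies in $L_0^+$ with colength $j\delta$, while $(Z^-)^jL_0^-$ contains $L_0^-$ with colength $j\delta$.

It follows that, among the exponents of the elementary divisors of $Z^jL_0$ relative to $L_0$, one is at least $j\delta/(7d)$ and another is at most $-j\delta/(7d)$. So the orbit of $L_0$ in $\mathcal B$ is unbounded, and $Z$ has no fixed point. □

**Lemma 5.2.** *There are lattices $\Lambda_j=Z^j\Lambda_0$ in $\hat K^n$, and a non-zero sequence $S$ with $S_0=S_n=0$, so that the array of $(\Lambda_0,\Lambda_a,\Lambda_{a+b})$ is $T(aS,bS)$ whenever $a,b\ge0$ and $a+b\le J$.*

**Proof:** A theorem of Bridson [Br] says that a cellular isometry of a piecewise Euclidean complex with finitely many shapes attains its least displacement. In a CAT(0) space, such an isometry either fixes a point or translates a geodesic line [BH, II.6.8]. So $Z$ translates a line in $\mathcal B$. Let $\Lambda_0$ be a lattice associated to a point $\alpha$ of this line.

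The points $\alpha,Z\alpha,\dots,Z^J\alpha$ are equally spaced along a segment, and the segment lies in an apartment. So there are a basis $e_1,\dots,e_n$ of $\hat K^n$ and a non-zero vector $\lambda$, with $\lambda_1\ge\dots\ge\lambda_n$ and $\sum\lambda_r=0$, for which
$$\Lambda_j=\bigoplus_r\hat O\,t^{j\lambda_r}e_r\qquad(0\le j\le J)$$
up to scale. By Lemma 3.6 we may ignore the scale, and also assume that $\det(e_1,\dots,e_n)=1$.

Let $S_i=\lambda_1+\dots+\lambda_i$. For the triple $(\Lambda_0,\Lambda_a,\Lambda_{a+b})$, the number $f(i,j,k)$ is the least value of
$$a\sum_{r\in I_1}\lambda_r+(a+b)\sum_{r\in I_2}\lambda_r=-a\sum_{r\in I_0}\lambda_r-b\sum_{r\in I_0\cup I_1}\lambda_r$$
over partitions of $\{1,\dots,n\}$ into sets $I_0,I_1,I_2$ of sizes $i,j,k$. Both sums on the right are largest when $I_0$ and $I_0\cup I_1$ are initial segments. So $f(i,j,k)=-aS_i-bS_{n-k}$. This vanishes at the three points $n\epsilon_0,n\epsilon_1,n\epsilon_2$, so $F=f$. □

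## 6. Bounds on dimension

**Theorem 6.1.** *Suppose $(X;\mu,\ell)$ has size $\tau$, and some wall system of dimension at most $d$ has slope $p/q$. Then*
$$\max(|p|,|q|)\le4^{680(\tau+7)d^3}.$$

**Proof:** We may assume $pq\ne0$. The element $s$ fixes every $x_j$. So $\mu$ and $\ell$ shift the sequence $(x_j)$ by integers $a$ and $b$, where $|a|=|q|$ and $|b|=|p|$. After perhaps inverting $z$, and then perhaps inverting $\ell$, we have $a,b>0$.

Take a sum of at most $\tau$ signed 4-tuples whose boundary is $c(\mu,\ell)$. Replace each $(g_0,\dots,g_3)$ by the array of $(g_0x,\dots,g_3x)$. By Corollary 3.8 the result is a signed sum $C$ of balanced 3-arrays, and $\partial C$ is the array of $(x_0,x_a,x_{a+b})$ minus that of $(x_0,x_b,x_{a+b})$.

Apply Section 5 with $J=a+b$, and let a tuple of lattices stand for its array. Subfamilies of $(L_j)$ realize the configurations of the corresponding points, so
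$$\partial C=(L_0,L_a,L_{a+b})-(L_0,L_b,L_{a+b}).$$

Next triangulate the prism over a triangle in the usual way:
$$\Pi(i,j,k)=(L_i,\Lambda_i,\Lambda_j,\Lambda_k)-(L_i,L_j,\Lambda_j,\Lambda_k)+(L_i,L_j,L_k,\Lambda_k).$$
These three arrays are balanced, by Lemma 3.6. If $\Sigma(i,j)=(L_i,\Lambda_i,\Lambda_j)-(L_i,L_j,\Lambda_j)$, then
$$\partial\Pi(i,j,k)=(\Lambda_i,\Lambda_j,\Lambda_k)-(L_i,L_j,L_k)-\Sigma(j,k)+\Sigma(i,k)-\Sigma(i,j).$$
Arrays are invariant under $Z$, so $\Sigma(a,a+b)=\Sigma(0,b)$ and $\Sigma(b,a+b)=\Sigma(0,a)$. The sides of the two prisms therefore cancel, and
$$\partial\big(C+\Pi(0,a,a+b)-\Pi(0,b,a+b)\big)=(\Lambda_0,\Lambda_a,\Lambda_{a+b})-(\Lambda_0,\Lambda_b,\Lambda_{a+b}).$$

By Lemma 5.2 the right side is $T(aS,bS)-T(bS,aS)$. So Theorem 4.4 applies with $m\le\tau+6$. It remains to note that $\binom{14d+3}{3}\le680d^3$. □

**Corollary 6.2.** *Suppose $\max(|p|,|q|)>4^{680(\tau+7)d^3}$. Then in every action of $\pi_1(X(p/q))$ on a CAT(0) cube complex of dimension at most $d$, the core of the filling fixes a point.*

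**Proof:** Combine Lemma 2.3 and Theorem 6.1. □

**Corollary 6.3.** *Suppose the interior of $X$ has a complete hyperbolic metric of finite volume. Then, for all but finitely many slopes, $X(p/q)$ is a closed hyperbolic 3-manifold of cubical dimension at least*
$$\left(\frac{\log_4\max(|p|,|q|)}{680(\tau+7)}\right)^{1/3}.$$
*In particular there are hyperbolic integral homology spheres, of Heegaard genus two and volume less than $2.03$, whose cubical dimension is arbitrarily large.*

**Proof:** By Thurston's Dehn surgery theorem [Th], all but finitely many fillings are hyperbolic, have volume less than that of $X$, and have a closed geodesic as core. The core then has infinite order, so it fixes no point in an action with finite stabilizers. Now apply Corollary 6.2.

For the last statement, use $1/q$ surgery on the figure eight knot. Its exterior has Heegaard genus two and volume $2.029\ldots$. □

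**Corollary 6.4.** *For the same slopes, if an $m$-fold cover of $X(p/q)$ has cubical dimension $d$, then $md$ is at least the bound in Corollary 6.3.*

**Proof:** An action of a subgroup of index $m$ induces an action of the whole group on the product of $m$ copies of the complex. If the first action has finite point stabilizers, so does the second. □

**Corollary 6.5.** *Suppose $\partial X$ is incompressible and $k\ge2$. If $p/q$ is the slope of an immersed surface in $X$ that has embedded boundary and is essential with the $k$-plane property, then*
$$\max(|p|,|q|)\le4^{680(\tau+7)(k-1)^3}.$$
*So for each $k$ these surfaces have only finitely many boundary slopes.*

**Proof:** Combine Lemma 2.4 and Theorem 6.1. □

We have no reason to think that the rate in Corollary 6.3 is sharp. Corollary 6.4 also leaves open whether there is a single $d$ so that every closed hyperbolic 3-manifold has some finite cover of cubical dimension at most $d$.
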